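\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Optimal Quantization for All Convex Costs at Once}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantization replaces a probability distribution by one with finitely many atoms. This paper determines how many atoms are needed when one approximation must serve every convex cost, smooth or not. Every distribution on the unit ball of a $d$-dimensional normed space lies, in the convex order, between two distributions with at most $(C/\eps)^{d/2}$ atoms whose expectations differ by at most $\eps$ on all $1$-Lipschitz convex functions. The constant $C$ is universal, and apart from its value the bound is optimal in every normed space. The result follows from a theorem on sublinear costs that assumes only a first moment. In particular, we show that a sum of norms of vectors in $\R^{d+1}$ can be sparsified to $(C/\eps)^{d/2}$ terms for all norms simultaneously, and that the worst-case Le Cam distance from an experiment with $d+1$ parameter values to the experiments with $n$ outcomes has exact order $n^{-2/d}$, uniformly in $d$ and $n$.
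\end{abstract}

\paragraph{\small Key words.}
{\small quantization, convex order, cubature, sparsification, comparison of experiments}

\paragraph{\small AMS subject classifications.}
{\small 60E15, 90C15, 65D32, 52A27, 62B15}

\section{Introduction}

Suppose that $X$ is a random vector and that we need $\E f(X)$ for many convex functions $f$ that are not known in advance. This happens in stochastic programming, where $f$ depends on a decision that is still to be made. It also happens in statistics, where data are compressed before a loss function is chosen. A standard approach is to divide the space into $n$ cells and move the mass of each cell to its barycenter. By Jensen's inequality, the resulting distribution gives a lower bound on $\E f(X)$ for every convex $f$. We ask how large $n$ must be for all of these bounds to be accurate together.

For bounded $X$ in $\R^d$ and Lipschitz $f$, cells of diameter $\eps$ give accuracy of order $\eps$ with about $\eps^{-d}$ atoms. If the cells may depend on $f$, about $\eps^{-d/2}$ atoms suffice. This paper shows that the smaller number is enough even when $f$ is unknown, for every distribution and with no loss as the dimension grows.

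It is convenient to state the problem in homogeneous form. A function $h\colon\R^{d+1}\to\R$ is \emph{sublinear} if it is convex and positively homogeneous. Equivalently, $h(x)=\max_{a\in P}\ip{a}{x}$ for a nonempty compact convex set $P$. Given a Borel probability measure $\mu$ on $\R^{d+1}$ with finite first moment, put
\[
\bar h(x)=h(x)+h(-x),\qquad W(h)=\int\bar h\,d\mu .
\]
Thus $\bar h(x)$ is the difference between the largest and the smallest linear piece of $h$ at $x$. The \emph{simultaneous quantization problem} is to find a Borel partition $A_1,\dots,A_n$ of $\R^{d+1}$, with $n$ as small as possible, such that
\begin{equation}\label{eq:partition}
0\le\int h\,d\mu-\sum_{j=1}^n h\Big(\int_{A_j}x\,d\mu\Big)\le\eps\,W(h)
\qquad\text{for every sublinear }h.
\end{equation}
In the \emph{cubature form} of the problem, we look instead for points $s_1,\dots,s_n\in\supp\mu$ and weights $w_j\ge0$ such that
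\begin{equation}\label{eq:cubature}
\Big|\int h\,d\mu-\sum_{j=1}^n w_jh(s_j)\Big|\le\eps\,W(h)
\qquad\text{for every sublinear }h.
\end{equation}

\paragraph{Main result}
Both forms of the problem have the same answer.

\begin{thm}\label{thm:main}
There is a universal constant $C$ with the following property. For every $d\ge1$, every $\eps\in(0,1]$, and every Borel probability measure $\mu$ on $\R^{d+1}$ with finite first moment, each of \eqref{eq:partition} and \eqref{eq:cubature} can be achieved with
\[
n\le(C/\eps)^{d/2}.
\]
If $\mu$ is uniform on the unit sphere, each of them requires $n\ge(64\eps)^{-d/2}$.
\end{thm}

The theorem has three consequences, each optimal up to a universal factor in the error.
\begin{enumerate}
\item A bounded distribution on $\R^d$ has lower and upper approximations in the convex order, with $n$ atoms and a gap of order $n^{-2/d}$ on all Lipschitz convex functions (Corollary~\ref{cor:order}).
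\item Any finite family of vectors in $\R^{d+1}$ has a weighted subfamily of size $(C/\eps)^{d/2}$ that preserves the sum of the norms within a factor $1\pm\eps$, for every norm (Corollary~\ref{cor:norms}).
\item An experiment with $d+1$ parameter values has a statistic with $n$ values that loses at most $Cn^{-2/d}$ under every prior and every payoff with values in $[0,1]$ (Corollary~\ref{cor:lecam}).
\end{enumerate}

Section~\ref{sec:background} reviews earlier work and the finite reduction available for a single cost. Section~\ref{sec:proof} proves the upper bounds in Theorem~\ref{thm:main}. Section~\ref{sec:applications} derives the three consequences. Section~\ref{sec:examples} gives the examples that prove the lower bounds.

\paragraph{Remarks on the formulation}
The problem is invariant under linear changes of variables and under adding a linear function to $h$. Convex functions on $\R^d$ enter by taking $\mu$ to be the law of $(X,1)$. The scale $W(h)$ cannot be replaced by $\int h\,d\mu$, even for nonnegative $h$. To see this, take $X$ Gaussian and $h(x,t)=(x-\tau t)^+$, with $\tau$ larger than all the barycenters.

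Throughout, $q=d+1$, the Euclidean norm is $|\cdot|$, and its unit ball is $D$. The letter $C$ denotes a universal constant that may change from line to line. We will use the standard volume estimate that, in a normed space of dimension $p$, a ball of radius $R$ contains at most $(1+2R/r)^p$ points at mutual distances at least $r$. In particular, it has an $r$-net of at most that size.

\section{Finite approximation of distributions}\label{sec:background}

\subsection{Background and related work}

In stochastic programming, the Jensen lower bound and the Edmundson--Madansky upper bound \cite{Madansky} are applied on the cells of a partition, which is usually refined for the problem at hand \cite{BL}. For a single convex function the right exponent goes back to Dudley \cite{Dudley} and to Bronshtein and Ivanov \cite{BI}: a convex body in $\R^{d+1}$ can be approximated within $\eps$ by a polytope with $O(\eps^{-d/2})$ facets or vertices.

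Vector quantization produces atoms that do not depend on the cost. Stationary quantizers \cite{GL} lie below the given law in the convex order, and the dual quantizers of Pag\`es and Wilbertz \cite{PW} lie above it; see also Jourdain and Pag\`es \cite{JP}. Their error bounds are of order $n^{-1/d}$ for Lipschitz costs and of order $n^{-2/d}$ for costs with Lipschitz gradient. Second-order bounds for nonsmooth convex costs were obtained by Lemaire, Montes, and Pag\`es \cite{LMP} in dimension one, and by Katscher, Novak, and Petras \cite{KNP} for Lebesgue measure on a cube. For general measures, small cells alone do not give such a bound.

\begin{example}[A fixed grid]
Divide $[0,1]^d$ into $n=k^d$ equal cubes. Let $X$ take two equally likely values in one cube, with first coordinates $\tau\pm1/(4k)$. For $f(x)=|x_1-\tau|$, passing to barycenters causes an error of $n^{-1/d}/4$.
\end{example}

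Random sampling does adapt to the measure. Together with Bronshtein's entropy estimate \cite{Bronshtein}, the usual chaining bound gives a uniform error over Lipschitz convex functions of order $n^{-1/2}$ for $d\le3$, of order $n^{-1/2}\log n$ for $d=4$, and of order $n^{-2/d}$ for $d\ge5$. The exponent is therefore already right for $d\ge5$. However, the constants in this argument depend on $d$, and the sample is neither a lower nor an upper approximation.

Much more is known for restricted families of costs. For the functions $|\ip{a}{x}|$, problem \eqref{eq:cubature} is the approximation of zonoids by zonotopes. In fixed dimension, the number of terms needed is $\eps^{-2d/(d+3)}$ up to logarithmic factors \cite{BLM,Matousek}; see \cite{LLW} for extensions. Jambulapati, Lee, Liu, and Sidford \cite{JLLS} sparsify a sum of given norms evaluated at a variable point, whereas here the points are given and the norm varies. For a channel with $d+1$ inputs and a fixed input distribution, Kartowsky and Tal \cite{KT} show that $n$ output letters lose $O_d(n^{-2/d})$ of the mutual information, matching the exponent in a lower bound of Tal \cite{Tal}.

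Our proof draws on several known techniques. The entropy bound follows the smoothing idea of Bronshtein and the coding scheme of Kolmogorov and Tikhomirov \cite{KoT}, carried out in Milman's position. The count of norms is of the kind used by Pisier \cite{PisierEntropy}. The nodes are hitting sets in the manner of Haussler and Welzl \cite{HW}, except for $d\le2$, where we use coverings adapted to the measure as in Birman and Solomyak \cite{BS}. The passage from nodes to barycenters is a homogeneous analogue of the weak transport duality and convex-order projection in \cite{GRST,ACJ}.

In summary, earlier bounds of the optimal order restrict the cost, the measure, or the dimension. To our knowledge, Theorem~\ref{thm:main} is the first that has none of these restrictions, and the first to determine the worst-case error up to a universal factor.

\subsection{Finite reduction for a single cost}

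If $h$ is a maximum of $n$ linear functions, then merging all the mass on which the same piece is active leaves $\int h\,d\mu$ unchanged. Han et al.\ \cite[Lemma~3.1]{Han} use this merging for piecewise concave costs, with the unnormalized barycenters as variables. We need the set of all such barycenters, which is classical in the comparison of experiments. Let $\mathcal A_n$ be the set of tuples $(a_1,\dots,a_n)$ of nonnegative functions in $L^\infty(\mu)$ with sum $1$, and put
\[
K_n=\Big\{\Big(\int a_j(x)\,x\,d\mu\Big)_{j=1}^n:\ a\in\mathcal A_n\Big\}\subset(\R^q)^n .
\]

\begin{prop}[Finite reduction, cf.\ \cite{Blackwell,DWW,Han}]\label{prop:reduction}
The set $K_n$ is compact and convex, and it has the following properties.
\begin{enumerate}
\item[(a)] Its support function at $(t_1,\dots,t_n)$ is $\int\max_j\ip{t_j}{x}\,d\mu$.
\item[(b)] If $b\in K_n$, then $\sum_jh(b_j)\le\int h\,d\mu$ for every sublinear $h$.
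\item[(c)] If $b\in K_n$, there is a Borel partition into at most $(q+1)n$ cells $A$ such that $\sum_jh(b_j)\le\sum_Ah(\int_Ax\,d\mu)$ for every sublinear $h$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $\mathcal A_n$ is convex and weak$^*$ compact, and $K_n$ is a continuous linear image of it. Part (a) follows by maximizing pointwise, and (b) is Jensen's inequality.

For (c), choose an extreme point $a$ of the set of tuples that produce $b$, and let $M=\{x:\max_ja_j(x)<1\}$. Suppose that $M$ contains $qn+1$ disjoint sets of positive measure. After shrinking these sets, we may assume that on each of them two fixed coordinates of $a$ are bounded away from zero. On the $i$th set, transfer a constant amount $c_i$ from one of these coordinates to the other. Preserving $b$ imposes only $qn$ homogeneous linear equations on $c$. A small nonzero solution and its negative then contradict extremality.

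Hence $M$ is null outside a set of at most $qn$ points. Make each of these points a cell, and divide the rest of the space according to which $a_j$ equals $1$. The remaining null set can be added to any cell. Each $b_j$ is the integral of $x$ over one cell plus fractions of the integrals over the singleton cells, so sublinearity gives (c).
\end{proof}

\section{Simultaneous quantization}\label{sec:proof}

We now prove the upper bounds in Theorem~\ref{thm:main}. The main step is to find a small set $S$ such that sublinear functions that agree on $S$ are close in $L^1(\mu)$. One separation argument then supplies weights on $S$, and a second one turns the weighted nodes into barycenters.

\subsection{Counting convex functions}

The universal constant comes from the following theorem of Milman \cite{Milman}; see \cite[Chapter~7]{PisierBook}.

\begin{prop}[Milman]\label{prop:milman}
There is a universal constant $C_0\ge1$ such that, for the unit ball $B$ of any norm on $\R^d$, there is an inner product with the following property. Each of $B$ and its polar $B^\circ$ can be covered by at most $C_0^d$ translates of the Euclidean ball $D$, and $D$ can be covered by at most $C_0^d$ translates of $B$ and by at most $C_0^d$ translates of $B^\circ$.
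\end{prop}

\begin{lem}\label{lem:entropy}
Fix a norm on $\R^d$ with unit ball $B$, and let $0<u\le1$. The convex $1$-Lipschitz functions $f\colon\R^d\to\R$ with $|f(0)|\le1$ can be divided into at most $\exp((C/u)^{d/2})$ classes, such that any two functions in a class differ by at most $u$ on $B$.
\end{lem}

\begin{proof}
Use the inner product of Proposition~\ref{prop:milman}, and put $R=C_0^d$ and $Z=B+B^\circ$. The convex set $Z$ is covered by at most $R^2$ balls of radius $2$. Also $B^\circ\subset RD$, since for $a\in B^\circ$ the segment $[-a,a]$ is covered by at most $R$ unit balls.

Consider the Moreau envelope
\[
F(z)=\min_{x\in\R^d}\big\{f(x)+\tfrac12|z-x|^2\big\}.
\]
It is convex, and its gradient is $1$-Lipschitz in the Euclidean norm and takes values in $B^\circ$. Moreover $-1-R^2/2\le F(0)\le1$. Let $G$ be the envelope of another such function $g$. For $x\in B$ and $a\in\partial f(x)\subset B^\circ$, the point $z=x+a$ lies in $Z$, and
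\[
F(z)=f(x)+\tfrac12|a|^2,\qquad G(z)\le g(x)+\tfrac12|a|^2 .
\]
Thus $f(x)-g(x)\le F(z)-G(z)$. By symmetry,
\begin{equation}\label{eq:moreau}
\sup_B|f-g|\le\sup_Z|F-G| .
\end{equation}

Put $r=\sqrt u/2$. Choose maximal $r$-separated sets $T\subset Z$ and $\Gamma\subset\R^d$ for the Euclidean norm, with $0\in T$. Then $|T|\le R^2(1+4/r)^d$. At each $t\in T$, record the integer $\lfloor F(t)/r^2\rfloor$ and a point of $\Gamma$ within distance $r$ of $\nabla F(t)$. If $F$ and $G$ have the same records, Taylor's formula at a nearest point of $T$ gives
\[
|F-G|\le r^2+2r^2+\tfrac12r^2\le u\qquad\text{on }Z.
\]
By \eqref{eq:moreau}, it remains to count the possible records.

Join two points of $T$ when their distance is at most $2r$. This graph is connected, because $Z$ is connected. Suppose that the record at $t$ is known and that $t'$ is a neighbor of $t$. The recorded gradient at $t'$ is within $4r$ of the one at $t$, which leaves at most $9^d$ choices. By Taylor's formula, $F(t')$ lies in a known interval of length $r^2+4r^2+2r^2$, which leaves at most $8$ choices for the integer. At the point $0$ there are at most $(3+2R/r)^d(4+R^2)/r^2$ records. Following a spanning tree, we find that the logarithm of the total number is at most
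\[
|T|\log(8\cdot9^d)+d\log(3+2R/r)+\log\frac{4+R^2}{r^2}\le(C/u)^{d/2}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:homogeneous}
Let $N$ be a norm on $\R^q$, and let $0<u\le1$. There is a family of at most $\exp((C/u)^{d/2})$ sublinear functions such that every sublinear $h\le N$ satisfies $|h-\tilde h|\le uN$ for some member $\tilde h$.
\end{lem}

\begin{proof}
A sublinear $h\le N$ is $1$-Lipschitz for $N$. Take a $1/2$-net $(e_i)$ of the unit sphere of $N$ with at most $5^q$ points, and linear functionals $\ell_i$ of norm one with $\ell_i(e_i)=1$. If $N(x)=1$ and $N(x-e_i)\le1/2$, then $1/2\le\ell_i(x)\le1$, and
\[
x=\ell_i(x)(e_i+3y)\qquad\text{with }y\in\ker\ell_i,\quad N(y)\le1.
\]
For each $i$, apply Lemma~\ref{lem:entropy} with accuracy $u/3$ to the functions $y\mapsto h(e_i+3y)/3$ on the $d$-dimensional space $\ker\ell_i$. Two sublinear functions that fall in the same class for every $i$ differ by at most $uN$. Choose one function for each combination of classes that occurs. The factor $5^q$ in the exponent is absorbed by increasing $C$.
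\end{proof}

\subsection{Choice of the nodes}

For $d\ge3$ the nodes will be random. For $d\le2$ that choice would lose a factor, and we use the following lemma instead.

\begin{lem}\label{lem:low}
Let $d\in\{1,2\}$, and let $\rho$ be a probability measure concentrated on a Borel set $E\subset[-1,1]^d$. For every integer $n\ge1$ there is a set $S\subset E$ with $|S|\le Cn$ such that
\[
\int|f-g|\,d\rho\le Cn^{-2/d}
\]
whenever $f,g\colon\R^d\to\R$ are convex, are $1$-Lipschitz for the Euclidean norm, and agree on $S$.
\end{lem}

\begin{proof}
For a bounded set $A$, let $e_f(A)$ be the uniform distance on $A$ from $f$ to the affine functions. If $A$ meets $E$, choose a simplex with vertices in $A\cap E$ whose volume, in the affine hull of $A\cap E$, is at least half of the supremum. Call its vertices the \emph{selected points} of $A$. There are at most three of them. By Cramer's rule, the barycentric coordinates of any point of $A\cap E$ are at most $2$ in absolute value. An affine function is therefore bounded on $A\cap E$ by six times its largest absolute value at the selected points. Consequently, if $f$ and $g$ agree at these points, then
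\begin{equation}\label{eq:local}
|f-g|\le7\big(e_f(A)+e_g(A)\big)\qquad\text{on }A\cap E.
\end{equation}

Let $d=1$. Cut $[-1,1]$ at the multiples of $1/n$ and at the quantiles of $\rho$ of orders $1/n,\dots,(n-1)/n$. Each resulting open interval $I$ has length and mass at most $1/n$. Let $S$ consist of the cut points that lie in $E$ and the selected points of the intervals. The slope of $f$ increases by at most $2$ in total, so $\sum_Ie_f(I)\le2/n$, and likewise for $g$. By \eqref{eq:local}, the integral is at most $28/n^2$.

Let $d=2$. Put the atoms of mass at least $1/n$ into $S$, and remove them from $\rho$. Only countably many lines contain two atoms or have positive measure for the nonatomic part of $\rho$. Rotate the axes so that neither is parallel to such a line. Every line parallel to an axis then has mass less than $1/n$.

We claim that $E$ can be covered by at most $\beta n$ closed squares $Q\subset[-5,5]^2$ with sides parallel to the axes, each of mass at most $5/n$, so that no point lies in more than $\beta$ of them. Here $\beta$ is universal. If the remaining mass is less than $1/n$, one square suffices. Otherwise, take for each $x\in E$ the smallest such square centered at $x$ with mass at least $1/n$. Its half-side lies in $(0,3)$. Its interior has mass at most $1/n$, and its boundary has mass at most $4/n$. The Besicovitch covering theorem for cubes \cite[Chapter~I]{Guzman} gives a subfamily that covers $E$ with overlap at most a universal constant $\beta$. Since each square has mass at least $1/n$, the subfamily has at most $\beta n$ members. This proves the claim. Add the selected points of these squares to $S$.

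Suppose first that $f$ is smooth, and let $Q$ have side $s$. Choose $(a,b)\in Q$ so that the integral of $f_{11}$ along the horizontal section through $(a,b)$ is at most $s^{-1}\int_Qf_{11}$, and the integral of $f_{22}$ along the vertical section is at most $s^{-1}\int_Qf_{22}$. We have
\[
f(x,y)=f(x,b)+f(a,y)-f(a,b)+\int_a^x\!\!\int_b^yf_{12}.
\]
The first two terms are within $\int_Qf_{11}$ and $\int_Qf_{22}$ of affine functions, and convexity gives $|f_{12}|\le\Delta f/2$. Hence $e_f(Q)\le\frac32\int_Q\Delta f$. By the divergence theorem,
\[
\sum_Qe_f(Q)\le\tfrac32\beta\int_{[-5,5]^2}\Delta f\le60\beta .
\]
By mollification, the bound $60\beta$ holds for every convex $1$-Lipschitz $f$. Now \eqref{eq:local} shows that $\int|f-g|\,d\rho\le(5/n)\cdot7\cdot120\beta$.
\end{proof}

\begin{prop}\label{prop:nodes}
For every $\eta\in(0,1]$ there is a set $S\subset\supp\mu\setminus\{0\}$ with $|S|\le(C/\eta)^{d/2}$ such that
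\[
\int(k-h)\,d\mu\le\eta\,W(k)
\]
whenever $0\le h\le k$ are sublinear and $h=k$ on $S$.
\end{prop}

\begin{proof}
If $\supp\mu$ lies on a line through the origin, at most two points suffice. Otherwise we restrict to its linear span, and so we may assume that it spans $\R^q$. By John's theorem, after a linear change of variables,
\[
|a|\le\int|\ip{a}{x}|\,d\mu\le\sqrt q\,|a|\qquad\text{for all }a\in\R^q.
\]
In particular, $m:=\int|x|\,d\mu\le q^{3/2}$. If $k$ is the support function of $P$, then $\bar k$ is the support function of $P-P$. Each $a\in P-P$ satisfies $|\ip{a}{x}|\le\bar k(x)$, and hence $|a|\le W(k)$. Thus $\bar k\le W(k)|\cdot|$. By homogeneity it is enough to treat $W(k)=1$, in which case
\begin{equation}\label{eq:normalized}
0\le h\le k\le\bar k\le|\cdot| .
\end{equation}

\emph{The case $d\le2$.} Push the measure $\|x\|_\infty\,d\mu$ forward under $x\mapsto x/\|x\|_\infty$. This preserves the integrals of $h$ and $k$ and gives a measure of mass at most $m\le6$ on the boundary of the cube $[-1,1]^q$. Divide it among the at most six facets. By \eqref{eq:normalized}, $h$ and $k$ are convex and $1$-Lipschitz on the hyperplane of each facet. Apply Lemma~\ref{lem:low} to each nonzero part after normalizing its mass, with $n$ of order $\eta^{-d/2}$. For $E$, take the points of the facet that are images of points of $\supp\mu$. Replacing each node by a preimage in $\supp\mu$ gives $S$.

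\emph{The case $d\ge3$.} We first construct a family $\mathcal N$ of at most $\exp(C^d)$ norms such that every $k$ as above has some $N\in\mathcal N$ with
\begin{equation}\label{eq:majorant}
k\le N\le5|\cdot|,\qquad\int N\,d\mu\le5 .
\end{equation}
Fix a Euclidean $(q^{-3/2}/4)$-net $\Lambda$ of $2D$ with $|\Lambda|\le(1+16q^{3/2})^q$. The norm $N_0=\bar k+q^{-3/2}|\cdot|$ satisfies $q^{-3/2}|\cdot|\le N_0\le2|\cdot|$ and $\int N_0\,d\mu\le2$. Take a $1/4$-net of its dual ball, in the dual norm, with at most $9^q$ points. Move each point to a nearest point of $\Lambda$. The resulting points $t_i$ have dual norm at most $5/4$, and every point of the dual ball is within dual distance $1/2$ of one of them. Hence $N(x)=2\max_i|\ip{t_i}{x}|$ satisfies $N_0\le N\le\frac52N_0$, which gives \eqref{eq:majorant}. At most $|\Lambda|^{9^q}\le\exp(C^d)$ norms arise in this way.

Let $u_j=2^{-j}$, and choose $J$ with $\eta/80<u_J\le\eta/40$. For $0\le j\le J$, a \emph{test set of level $j$} is a set
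\[
\{x:\tilde k(x)-\tilde h(x)>2u_jN(x)\},
\]
where $N\in\mathcal N$ and $\tilde h,\tilde k$ belong to the family given by Lemma~\ref{lem:homogeneous} for $N$ and $u_j$. There are at most $e^{H_j}$ such sets, where $H_j=(C_1/u_j)^{d/2}$ and $C_1\ge2$ is universal.

Draw $n=\lceil8mH_J\rceil$ independent points from the probability measure $d\rho=|x|\,d\mu/m$. A test set of level $j$ with $\rho$-measure greater than $2H_j/n$ is missed with probability at most $e^{-2H_j}$. Since $H_j\ge2^{j+1}$, we have $\sum_je^{-H_j}<1$. We can therefore fix a sample $S\subset\supp\mu\setminus\{0\}$ that meets all of these sets. Its size is at most $(C/\eta)^{d/2}$.

Suppose now that $h=k$ on $S$. Choose $N$ as in \eqref{eq:majorant}, and let $\varphi=(k-h)/N\in[0,1]$ away from the origin. At level $j$, take approximations $\tilde h$ and $\tilde k$ of $h$ and $k$. Their test set contains $\{\varphi>4u_j\}$ and is disjoint from $S$. It follows that
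\[
\int_{\{\varphi>4u_j\}}N\,d\mu\le5m\,\rho(\varphi>4u_j)\le\frac{10mH_j}{n}.
\]
Multiplying the pointwise inequality $\varphi\le4u_J+\sum_{j=0}^J4u_j\mathbf 1_{\{\varphi>4u_j\}}$ by $N$ and integrating, we obtain
\[
\int(k-h)\,d\mu\le20u_J+\frac{40m}{n}\sum_{j=0}^Ju_jH_j .
\]
Because $d\ge3$, the terms $u_jH_j$ increase by a factor of at least $\sqrt2$ at each step. Their sum is thus at most $4u_JH_J$, and the right-hand side is at most $40u_J\le\eta$.
\end{proof}

\subsection{Cubature form}

The maximum of two sublinear functions is sublinear. This allows us to pass from equalities on $S$ to inequalities on $S$.

\begin{lem}\label{lem:comparison}
Let $\eta\le1/8$, and let $S$ be given by Proposition~\ref{prop:nodes}. If $h$ and $h'$ are sublinear and $h'\le h$ on $S$, then
\[
\int(h'-h)\,d\mu\le6\eta\big(W(h)+W(h')\big).
\]
\end{lem}

\begin{proof}
Put $g=h'-h$ and $W=W(h)+W(h')$. We may assume that $\int g\,d\mu>0$, so that $\int|g|\,d\mu\le2\int g^+d\mu$. Subtracting linear minorants from $h$ and $h'$, write $g=h_0'-h_0+\ell$, where $h_0,h_0'$ are nonnegative and sublinear and $\ell$ is linear. Then $W(h_0)+W(h_0')=W$, and
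\[
\int|\ell|\,d\mu\le\int(|g|+h_0+h_0')\,d\mu\le2\int g^+d\mu+W.
\]
The functions $h_1=h_0+\ell^-$ and $k_1=\max(h_1,h_0'+\ell^+)$ are nonnegative and sublinear. Their difference is $k_1-h_1=g^+$, which vanishes on $S$. Since $k_1\le h_0+h_0'+|\ell|$, Proposition~\ref{prop:nodes} gives
\[
\int g^+d\mu\le\eta\Big(W+2\int|\ell|\,d\mu\Big)\le\eta\Big(3W+4\int g^+d\mu\Big).
\]
As $4\eta\le1/2$, we conclude that $\int g^+d\mu\le6\eta W$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main}, upper bound for \eqref{eq:cubature})]
Put $\delta=\eps/2$, and take $S$ from Proposition~\ref{prop:nodes} with $\eta=\delta/6$. For $v\in\R^S$, define
\[
p(v)=\inf\Big\{\int(h-h')\,d\mu+\delta\big(W(h)+W(h')\big):\ h,h'\text{ sublinear},\ h-h'\ge v\text{ on }S\Big\}.
\]
Since $0\notin S$, a large multiple of $|\cdot|$ together with $h'=0$ is feasible, so $p(v)<\infty$. Feasible pairs can be added and multiplied by positive numbers, and the objective is additive and positively homogeneous. Lemma~\ref{lem:comparison} gives $p(0)=0$, and hence $p(v)\ge-p(-v)>-\infty$. Thus $p$ is a finite sublinear function on $\R^S$, and it has a linear minorant $v\mapsto\sum_{s\in S}w_sv(s)$.

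If $v\le0$, then $p(v)\le0$. Hence every $w_s$ is nonnegative. For a sublinear $h$, use the pair $(h,0)$ with $v=h|_S$ and the pair $(0,h)$ with $v=-h|_S$. This gives
\begin{equation}\label{eq:weights}
\Big|\int h\,d\mu-\sum_{s\in S}w_sh(s)\Big|\le\delta\,W(h),
\end{equation}
which implies \eqref{eq:cubature}.
\end{proof}

\subsection{Partition form}

The weighted nodes need not be barycenters of cells. The upper estimate in \eqref{eq:weights} nevertheless places them close to $K_n$, and the lower estimate then carries over to a point of $K_n$.

\begin{proof}[Proof (of Theorem~\ref{thm:main}, upper bound for \eqref{eq:partition})]
The case $\mu(\{0\})=1$ is trivial. Otherwise let $y_1,\dots,y_n$ be the vectors $w_ss$ in \eqref{eq:weights}. Given $t_1,\dots,t_n\in\R^q$, apply \eqref{eq:weights} to $h(x)=\max_j\ip{t_j}{x}$:
\[
\sum_j\ip{t_j}{y_j}\le\sum_jh(y_j)\le(1+\delta)\int h(x)\,d\mu+\delta\int h(-x)\,d\mu .
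\]
By Proposition~\ref{prop:reduction}(a), the right-hand side is the support function of the compact convex set $(1+\delta)K_n-\delta K_n$. Therefore $y=(1+\delta)b-\delta b'$ for some $b,b'\in K_n$.

Now let $h$ be any sublinear function. By sublinearity and Proposition~\ref{prop:reduction}(b),
\[
\sum_jh(y_j)\le\sum_jh(b_j)+\delta\sum_j\big(h(b_j)+h(-b_j')\big)\le\sum_jh(b_j)+\delta\,W(h).
\]
Together with \eqref{eq:weights}, this gives $\sum_jh(b_j)\ge\int h\,d\mu-2\delta W(h)$. Since $2\delta=\eps$, the partition of Proposition~\ref{prop:reduction}(c) satisfies the right-hand inequality in \eqref{eq:partition}. The left-hand inequality is Jensen's. The number of cells is at most $(d+2)n\le3^dn\le(C/\eps)^{d/2}$.
\end{proof}

\section{Applications}\label{sec:applications}

This section derives the three consequences listed in the introduction. The first needs an additional argument to produce the upper approximation.

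\subsection{Bounds in the convex order}

We write $X\le_{\rm cx}Y$ if $\E f(X)\le\E f(Y)$ for every convex $f\colon\R^d\to\R$.

\begin{cor}\label{cor:order}
Let $X$ take values in the unit ball $B$ of a norm on $\R^d$, and let $\eps\in(0,1]$. There are random vectors $X_-\in B$ and $X_+\in4B$, each with at most $(C/\eps)^{d/2}$ values, such that $X_-\le_{\rm cx}X\le_{\rm cx}X_+$ and
\[
\E f(X_+)-\E f(X_-)\le\eps
\]
for every convex $1$-Lipschitz $f$. Moreover, $X_-$ is the conditional expectation of $X$ given a finite partition of $B$.
\end{cor}

\begin{proof}
Apply \eqref{eq:partition} to the law of $(X,1)$ with accuracy $\eta=\eps/20$, and let $X_-$ be the corresponding conditional expectation. Let $f$ be convex, and suppose that its subgradients at points of $B$ have dual norm at most $L$. The function
\[
h(x,t)=\sup\big\{\ip{a}{x}+t\big(f(z)-\ip{a}{z}\big):\ z\in B,\ a\in\partial f(z)\big\}
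\]
is sublinear. For $x\in B$ we have $h(x,1)=f(x)$ and $\bar h(x,1)=\sup_{z,a}\{f(x)-f(z)-\ip{a}{x-z}\}\le4L$. Hence
\begin{equation}\label{eq:jensen}
0\le\E f(X)-\E f(X_-)\le4\eta L .
\end{equation}

Let $V$ be a $1$-net of $4B$ with at most $9^d$ points. Comparing support functions shows that the convex hull of $V$ contains $3B$. For any convex $f$, put $M=\max_Vf$, so that $\psi=M-f$ is concave and nonnegative on $3B$. Let $x,y\in B$ and $a\in\partial f(x)$. Since $x+2B\subset3B$, we have $2\|a\|_*\le\psi(x)$. Since $2y-x\in3B$, we have $\psi(x)\le2\psi(y)$. We may therefore take $L=\E\psi(X_-)$ in \eqref{eq:jensen}, which gives
\[
\E f(X)\le(1-4\eta)\,\E f(X_-)+4\eta\max_Vf .
\]
As $f$ ranges over the convex functions, the vectors
\[
\big(\E f(X)-(1-4\eta)\,\E f(X_-)-4\eta f(v)\big)_{v\in V}
\]
thus form a convex cone that misses the open positive orthant. Separating the two sets gives a probability vector $\lambda$ on $V$ whose inner product with every vector of the cone is nonpositive. Let the law of $X_+$ be $(1-4\eta)$ times the law of $X_-$ plus $4\eta\lambda$. Then $X\le_{\rm cx}X_+$. For $1$-Lipschitz $f$, we have $\E f(X_+)-\E f(X_-)\le4\eta\cdot5=\eps$.
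\end{proof}

Some enlargement of $B$ is necessary here. No finitely supported law inside a disk dominates the uniform law on that disk.

\paragraph{Scenario generation for two-stage programs}
Consider a first-stage decision $z$ and the recourse cost
\[
Q(z,x)=\min\{c^Ty:\ Ay=x-Tz,\ y\ge0\}=\max\{\lambda^T(x-Tz):\ A^T\lambda\le c\},
\]
where the dual feasible set is nonempty and bounded by $L$ in the dual norm. Each $Q(z,\cdot)$ is convex and $L$-Lipschitz. The programs obtained by substituting $X_-$ and $X_+$ for $X$ therefore enclose the true optimal value in an interval of length at most $L\eps$. The scenarios are chosen before $A$, $T$, and $c$ are known.

\subsection{Sums of norms}

\begin{cor}\label{cor:norms}
Let $x_1,\dots,x_m\in\R^{d+1}$ and $\eps\in(0,1]$. There are weights $w_i\ge0$, at most $(C/\eps)^{d/2}$ of them nonzero, such that for every norm on $\R^{d+1}$,
\[
(1-\eps)\sum_i\|x_i\|\le\sum_iw_i\|x_i\|\le(1+\eps)\sum_i\|x_i\| .
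\]
\end{cor}

\begin{proof}
Apply \eqref{eq:cubature} with accuracy $\eps/2$ to the empirical measure of the $x_i$, and multiply the weights by $m$. For a norm $h$ we have $\bar h=2h$.
\end{proof}

\subsection{Statistical experiments}

An \emph{experiment} $\mathcal E$ is a family $(P_\theta)_{\theta\in\Theta}$ of probability measures on a measurable space. A \emph{decision problem} consists of a finitely supported prior $\pi$, a finite set of actions, and a payoff $u(\theta,a)\in[0,1]$. Write $\operatorname{val}(\mathcal E)$ for the largest expected payoff when the action may depend on the observation. By the randomization criterion \cite{LeCam,Torgersen}, the Le Cam distance, normalized to be at most $1$, is
\[
\Delta(\mathcal E,\mathcal F)=\sup|\operatorname{val}(\mathcal E)-\operatorname{val}(\mathcal F)|,
\]
where the supremum is over all decision problems.

\begin{cor}\label{cor:lecam}
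Suppose that the measures $P_\theta$ span a linear space of dimension at most $d+1$, as is the case when $|\Theta|=d+1$. For every $n\ge1$ there is a statistic $T$ with at most $n$ values such that the experiment $\mathcal E_T$ of observing only $T$ satisfies
\[
\Delta(\mathcal E,\mathcal E_T)\le Cn^{-2/d}.
\]
\end{cor}

\begin{proof}
We may assume that $\eps:=Cn^{-2/d}\le1$, with $C$ as in Theorem~\ref{thm:main}. Choose $d+1$ of the measures that span the others, with repetitions if necessary, and let $P$ be their average. Let $X\in\R^{d+1}$ be the vector of their densities with respect to $P$. Then $dP_\theta/dP=\ip{c_\theta}{X}$ for suitable vectors $c_\theta$. Apply \eqref{eq:partition} to the law of $X$ under $P$, and let $T$ be the index of the cell that contains $X$.

For a decision problem, put $h(x)=\max_a\sum_\theta\pi_\theta u(\theta,a)\ip{c_\theta}{x}$. Then
\[
\operatorname{val}(\mathcal E)=\int h(X)\,dP,\qquad
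\operatorname{val}(\mathcal E_T)=\sum_jh\Big(\int_{\{T=j\}}X\,dP\Big).
\]
Since $0\le u\le1$, we have $\bar h(X)\le\sum_\theta\pi_\theta\,dP_\theta/dP$ almost surely. Hence $W(h)\le1$, and \eqref{eq:partition} gives the result.
\end{proof}

\section{Extremal examples}\label{sec:examples}

This section proves the lower bounds through three examples. Each exhibits two costs that an approximation with $n$ atoms cannot tell apart. The last two use a standard volume estimate from quantization theory \cite{GL}. If $X$ is uniform on a convex body $K\subset\R^d$, then for any points $a_1,\dots,a_n$,
\begin{equation}\label{eq:volume}
\E\min_j|X-a_j|^2\ge\frac18\Big(\frac{\vol K}{\vol D}\Big)^{2/d}n^{-2/d}.
\end{equation}
Indeed, the balls of radius $(\vol K/(2n\vol D))^{1/d}$ around the $a_j$ cover at most half of $K$.

\paragraph{The uniform measure on the sphere}
Let $\mu$ be uniform on the unit sphere of $\R^{d+1}$. Either \eqref{eq:partition} or \eqref{eq:cubature} provides vectors $y_1,\dots,y_n$ with $|\int h\,d\mu-\sum_jh(y_j)|\le\eps W(h)$ for every seminorm $h$. The seminorms
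\[
h_1(x)=|x|,\qquad h_2(x)=\max_{j:\,y_j\ne0}\frac{|\ip{x}{y_j}|}{|y_j|}
\]
agree at every $y_j$, where an empty maximum is zero. Both have $W\le2$. Hence $\int(1-h_2)\,d\mu\le4\eps$.

For a unit vector $e$ and $0<s<1$, the substitution $v=st$ shows that
\[
\mu\big(|\ip{x}{e}|\ge\sqrt{1-s^2}\big)=\frac{\int_0^sv^{d-1}(1-v^2)^{-1/2}\,dv}{\int_0^1t^{d-1}(1-t^2)^{-1/2}\,dt}\le s^d .
\]
Take $s=(2n)^{-1/d}$. Then $1-h_2\ge s^2/2$ on a set of measure at least $1/2$, so $4\eps\ge s^2/4\ge n^{-2/d}/16$. This gives $n\ge(64\eps)^{-d/2}$ and completes the proof of Theorem~\ref{thm:main}. Seminorms are limits of norms, and $\mu$ is a limit of empirical measures uniformly over $1$-Lipschitz functions. The example therefore also shows that Corollary~\ref{cor:norms} is optimal.

\paragraph{A distribution in an arbitrary normed space}
Given a unit ball $B\subset\R^d$, use the inner product of Proposition~\ref{prop:milman}, and put $K=B\cap B^\circ\cap D$. The ball $D$ is covered by at most $C_0^{2d}$ sets of the form $D\cap(x+B)\cap(y+B^\circ)$, and each of these lies in a translate of $2K$. Hence $\vol D\le(2C_0^2)^d\vol K$.

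Let $X$ be uniform on $K$, and let $Y$ be any random vector with values $y_1,\dots,y_n$. Put
\[
f(x)=\max_{a\in K}\big\{\ip{a}{x}-\tfrac12|a|^2\big\},\qquad
g(x)=\max_{j}\big\{\ip{a_j}{x}-\tfrac12|a_j|^2\big\},
\]
where $a_j\in K$ attains the first maximum at $x=y_j$. Both functions are convex, and they are $1$-Lipschitz because $K\subset B^\circ$. They agree at every $y_j$, while $f(x)-g(x)=\frac12\min_j|x-a_j|^2$ on $K$. By \eqref{eq:volume}, for one of them the expectations under $X$ and $Y$ differ by at least $n^{-2/d}/(128C_0^4)$. Thus Corollary~\ref{cor:order} is optimal for every norm.

\paragraph{An experiment with $d+1$ parameter values}
Let $P_0$ be uniform on $K=[-1,1]^d$. For $\theta=1,\dots,d$, let $P_\theta$ have density $1+\omega_\theta$ with respect to $P_0$. Take the prior $\pi_0=1/2$, $\pi_\theta=1/(2d)$, actions $a\in K$, and payoffs
\[
u(\theta,a)=\frac{1+a_\theta}{2},\qquad
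u(0,a)=\frac34-\frac1{2d}\sum_{\theta=1}^d\Big(a_\theta+\frac{a_\theta^2}{2}\Big).
\]
These lie in $[0,1]$ and are continuous in $a$, so this problem is a limit of problems with finitely many actions. The expected payoff of a rule $\omega\mapsto a(\omega)$ equals a constant minus $\frac1{8d}\int|\omega-a(\omega)|^2\,dP_0$. Since $\vol D\le(2\pi e/d)^{d/2}$, inequality \eqref{eq:volume} shows that restricting the problem to any $n$ actions lowers its value for $\mathcal E$ by at least $n^{-2/d}/(32\pi e)$.

Let $\mathcal F$ be any experiment with the same parameter set and $n$ outcomes. An optimal rule for $\mathcal F$ uses at most $n$ actions, and restricting the problem to those actions does not change its value for $\mathcal F$. Comparing the restricted and the unrestricted problem gives
\[
\Delta(\mathcal E,\mathcal F)\ge\frac{n^{-2/d}}{64\pi e}.
\]
Corollary~\ref{cor:lecam} is therefore optimal, even among experiments that do not come from a statistic of $\mathcal E$.

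\section{Conclusions}

This paper shows that the worst-case number of atoms needed to approximate all sublinear costs on $\R^{d+1}$ with accuracy $\eps$ lies between $(64\eps)^{-d/2}$ and $(C/\eps)^{d/2}$. The atoms may be taken to be either barycenters of a partition or weighted points of the support. The proof finds a set of nodes that determines convex functions in mean, and then obtains the weights and the partition by duality. As applications, we obtain the optimal order of scenario bounds in the convex order, of sparsification for all norms, and of the Le Cam distance to finite experiments, in each case with constants that do not depend on the dimension.

\end{document}
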